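# On removable sets for the noise of the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The directed landscape attaches a $\sigma$-field to each open subset of space-time. We ask which closed sets can be deleted without loss of information, and we find the critical Hausdorff dimension. In particular, the landscape can be glued along every fixed curve of Hölder exponent greater than $1/3$, and this exponent is sharp. We also determine the spectral dimension of its noise.

## 1. Definitions and main results

The *directed landscape* of Dauvergne, Ortmann and Virág ([DOV]) is the scaling limit of Brownian last passage percolation. It is a random continuous function $\mathcal L(x,s;y,t)$, $s<t$, which is independent over disjoint time intervals and satisfies
$$\mathcal L(x,s;y,u)=\max_{z}\,[\mathcal L(x,s;z,t)+\mathcal L(z,t;y,u)],\qquad s<t<u.$$
A *path* is a continuous function $\pi$ on a compact time interval, identified with its graph. Its *length* is the infimum of $\sum_i\mathcal L(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$ over partitions of the interval. A path from $p$ to $q$ of length $\mathcal L(p;q)$ is a *geodesic*. For open $V\subset\mathbf R^2$, let $\mathcal L_V(p;q)$ be the supremum of the lengths of paths from $p$ to $q$ inside $V$. Rectangles have sides parallel to the axes, and all $\sigma$-fields are completed.

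**Definition 1.1.** For open $U\subset\mathbf R^2$, $\mathcal F(U)$ is the $\sigma$-field generated by the functions $\mathcal L_R$, where $R\subset U$ is a bounded open rectangle.

Himwich and Parekh ([HP]) proved that the fields $\mathcal F(\mathbf R\times(s,t))$ form a black noise in the sense of Tsirelson (cf. [T]). We call it the *temporal noise*. Ganguly, Ginsburg and Himwich ([GGH], Th. 1.9) proved Virág's conjecture that the landscape is a two-dimensional black noise. We use their theorem in the following form: *if a locally finite family of horizontal and vertical lines cuts an open rectangle $R$, bounded or not, into open cells $R_i$, then*
$$\mathcal F(R)=\bigotimes_i\mathcal F(R_i),\tag{1.1}$$
*that is, the $\mathcal F(R_i)$ are independent and generate $\mathcal F(R)$.*

Disjoint open sets therefore have independent fields. The two sides of a rough curve, however, need not determine the whole landscape.

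**Definition 1.2.** A nonrandom closed set $A\subset\mathbf R^2$ is *removable* if $\mathcal F(A^c)=\mathcal F(\mathbf R^2)$.

To find the removable sets is the problem of extending a noise beyond rectangles (cf. [T], Sect. 11). For critical percolation, Schramm and Smirnov ([SS], Rem. 1.8) indicate the critical dimension $5/4$. Ellis and Feldheim ([EF], Sect. 7) posed the problem for the Brownian web, and also asked for a domain to which the extension fails. For the landscape, (1.1) covers horizontal and vertical lines. Bhatia ([B]) treated two curves which depend on $\mathcal L$: an interface carries no additional information, whereas a geodesic does. To our knowledge, no nonrandom set of zero area was known to be nonremovable.

We equip space-time with the metric
$$|x-y|^{1/2}\vee|t-s|^{1/3},$$
and write $\mathcal H_*^a$ and $\dim_*$ for its Hausdorff measures and dimension. The plane has dimension $5$, a vertical line $\{x\}\times\mathbf R$ has dimension $3$, and a horizontal line has dimension $2$.

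**Theorem 1.1.** *Let $A\subset\mathbf R^2$ be closed.*

*(i) If $\mathcal H_*^4(A)=0$, then $A$ is removable.*

*(ii) If $\dim_*A>4$, then $A$ is not removable.*

Below, $\dim$ is the ordinary Hausdorff dimension on $\mathbf R$.

**Corollary 1.1.** *(i) Let $U^\pm=\{(x,t):\pm(x-\phi(t))>0\}$. If $\phi:\mathbf R\to\mathbf R$ is locally Hölder continuous of some order greater than $1/3$, then*
$$\mathcal F(\mathbf R^2)=\mathcal F(U^-)\otimes\mathcal F(U^+).$$
*This fails for almost every sample path $\phi$ of a fractional Brownian motion of index less than $1/3$.*

*(ii) Let $\Theta\subset\mathbf R$ be closed. The set $\mathbf R\times\Theta$ is removable if $\dim\Theta<2/3$ and is not if $\dim\Theta>2/3$. The same holds for $\Theta\times\mathbf R$, with $1/2$ in place of $2/3$.*

Thus the middle-thirds Cantor set can be deleted as a set of times, but not as a set of places.

**Definition 1.3.** For $\Phi\in L_2(\mathcal F(\mathbf R^2))$ and closed $A$, put
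$$I_\Phi(A)=\mathbf E\big[(\Phi-\mathbf E[\Phi\,|\,\mathcal F(A^c)])^2\big].$$
The *spectral measure* $\mu_\Phi$ is the finite measure on compact, possibly empty, sets $S\subset\mathbf R^2$ which has total mass $\mathbf E\Phi^2$ and satisfies
$$\mu_\Phi(S\cap A\neq\emptyset)=I_\Phi(A)\quad\text{for all closed }A.\tag{1.2}$$

Its construction is recalled in Section 2. The projection $\hat S$ of $S$ to the time axis is the spectral set of the temporal noise.

**Theorem 1.2.** *For every $\Phi$, we have $\dim_*S\le1$ and $\dim\hat S\le1/3$, $\mu_\Phi$-a.e. Neither constant can be lowered.*

The noise of coalescing Brownian motions has spectral sets of dimension $1/2$ (Tsirelson; see also [WW], Cor. 1.1). It is therefore not isomorphic to the temporal noise of the landscape, nor to any subnoise of it. We do not decide the case $\dim_*A=4$, $\mathcal H^4_*(A)>0$, nor whether almost every nonempty spectral set has dimension exactly $1$.

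The proofs rest on two estimates for *joinings* of the landscape. The first gives the effect of resampling one small box, up to constant factors. The second shows that the effects of the boxes in a thinned fractal add up. We read hitting probabilities of spectral sets from joinings, as Warren and Watanabe ([WW]) do for Harris flows. For the study of spectra through local resampling in percolation, see [GPS].

## 2. Known estimates and the joining of landscapes

From now on, $p=(0,0)$, $q=(0,1)$, $F=\mathcal L(p;q)$, and $\gamma$ is the geodesic from $p$ to $q$. Put
$$\mathcal K(x,s;y,t)=\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}.$$
The positive constants $c,C$ may change from line to line. We use four known facts.

**(L1)** ([DOV], Sects. 10, 12, 13.) The law of $\mathcal K$ is invariant under translations, under the reflection $(x,t)\mapsto(-x,-t)$ with the endpoints exchanged, and under the shears $(x,t)\mapsto(x+at,t)$. Under $(x,t)\mapsto(a^2x,a^3t)$ it scales by the factor $a$. The process $\mathcal K(p;\cdot,1)$ is the stationary Airy$_2$ process; in particular, $F$ is unbounded above. Almost surely, geodesics exist for all endpoints, and for fixed endpoints the geodesic is a.s. unique.

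**(L2)** ([DOV], Cor. 10.7, Th. 1.7 and Prop. 12.3.) Let $\Lambda$ be the least number $\ge1$ such that, for all $x,y$ and $0\le s<t\le1$,
$$|\mathcal K(x,s;y,t)|\le\Lambda(t-s)^{1/3}\log^2\frac{4+|x|+|y|}{t-s},\qquad|\gamma(t)-\gamma(s)|\le\Lambda(t-s)^{2/3}\log\frac4{t-s}.$$
Then $\mathbf P(\Lambda>u)\le Ce^{-cu}$.

**(L3)** (Dauvergne [D], Th. 1.1, Rem. 1.2 and Cor. 1.3.) For $b\ge1$, the law of $\mathcal L(p;\cdot,1)-F$ on $[-b,b]$ has a density at most $e^{Cb^3}$ with respect to two-sided Brownian motion of variance $2$.

The theorem in [D] concerns $[0,2b]$, where it bounds the density at $f$ by $\exp(Cb^3-c|f(2b)|^{3/2})$. Centering the interval adds the drift $2b$, whose Cameron–Martin factor is absorbed by this bound.

**(L4)** (Bates, Ganguly and Hammond [BGH], Th. 1.16, based on [Ha].) For two intervals of length $\rho\le1$, the probability that two disjoint geodesics run from the first at time $0$ to the second at time $1$ is at most $C\rho^{5/4}$. The bound proved there is $\rho^{3/2-o(1)}$, and by (L1) the positions of the intervals do not matter.

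By (L1), (L3) and Kolmogorov's criterion, we also have:

**(L5)** For $\alpha<1/2$, the $\alpha$-Hölder constant of $\mathcal K(\cdot,0;\cdot,1)$ on a unit square has all moments, and its law does not depend on the square.

Define the *deficit* of a point by
$$\Delta_s(x)=F-\mathcal L(p;x,s)-\mathcal L(x,s;q)\ge0.$$
For times in $[0,1]$, (L2) gives
$$|\mathcal K(x,s;y,t)|\le C\Lambda\log^2(4+|x|+|y|),\qquad\Delta_s(x)\ge x^2-C\Lambda^2,\qquad|\gamma|\le C\Lambda.\tag{2.1}$$

We next construct $\mu_\Phi$. Since paths are compact, $\mathcal F(U)$ is continuous along increasing unions of open sets. Hence $I_\Phi$ is continuous along decreasing sequences of closed sets.

Cut the plane into dyadic squares of level $n$. By (1.1), $\Phi$ has an orthogonal Hoeffding decomposition indexed by finite unions $S_n$ of closed squares. The squared norms of its terms define measures which are consistent in $n$. In their projective limit, put $S=\bigcap_nS_n$. If $A_n$ is the union of the squares meeting $A$, then $\{S_n\cap A\ne\emptyset\}$ has measure $I_\Phi(A_n)$. Letting $n\to\infty$ gives (1.2).

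The construction also shows that $\Phi\mapsto\mu_\Phi$ is continuous in total variation. By (1.2), $I_\Phi$ is monotone and countably subadditive.

**Definition 2.1.** For closed $A$, the *$A$-joining* is a pair $(\mathcal L,\mathcal L^A)$ of copies of the landscape which coincide on $\mathcal F(A^c)$ and are conditionally independent given it. The copy of a functional $\Phi$ is denoted by $\Phi^A$.

**Lemma 2.1.** *Almost surely, every path avoiding $A$ has the same length for $\mathcal L$ and for $\mathcal L^A$.*

*Proof.* We have $\mathcal L_R=\mathcal L^A_R$ at all rational pairs of points, for all rational open rectangles $R\subset A^c$. By (L2), a geodesic of either landscape between sufficiently close points of a compact subset of $R$ stays in $R$. Thus $\mathcal L=\mathcal L^A$ at such rational pairs, and by continuity at all sufficiently close pairs. Since refinement decreases the sums defining a length, these pairs determine the lengths in question. ∎

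It follows that $\mathcal L_V$ is $\mathcal F(U)$-measurable for every open $V\subset U$. So the fields $\mathcal F(U)$ are covariant under the symmetries in (L1), shears included. It also follows that $\mathcal L=\mathcal L^A$ on any closed horizontal strip whose interior avoids $A$.

Write $I=I_F$. We have $I_\Phi(A)=\frac12\mathbf E(\Phi-\Phi^A)^2$, and $F\le F^A$ when $\gamma$ avoids $A$. Therefore
$$I(A)=\mathbf E\big[(F-F^A)_+^2;\ \gamma\text{ meets }A\big]\le C\,\mathbf P(\gamma\text{ meets }A)^{1/2}.\tag{2.2}$$

Let $B$ and $J$ be finite unions of closed rectangles with disjoint interiors. By (1.1), we may resample $B$, $J$, or both, using one independent copy of each. This gives four landscapes $\mathcal L,\mathcal L^B,\mathcal L^J,\mathcal L^{BJ}$. Put
$$D=F-F^B-F^J+F^{BJ},\qquad I(B,J)=\mu_F(S\text{ meets both }B\text{ and }J).$$
Then $I(B,J)=I(B)+I(J)-I(B\cup J)=\frac14\mathbf ED^2$. The event $\{D\ne0\}$ is unchanged if the two copies of $B$, or of $J$, are exchanged. Since $D^2\le2(F-F^B)^2+2(F^J-F^{BJ})^2$, we obtain
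$$I(B,J)\le2\,\mathbf E\big[(F-F^B)_+^2;\ \gamma\text{ meets }B,\ D\ne0\big].\tag{2.3}$$

Finally, $A+z$ denotes the translate of $A$ by $(z,0)$, and
$$\bar I(A)=\int_{\mathbf R}I(A+z)\,dz,\qquad\bar I(B,J)=\int_{\mathbf R}I(B+z,J+z)\,dz.$$

## 3. Resampling one box: The proof of Th. 1.1 (i)

An *$\epsilon$-box* is a translate of $[0,\epsilon^2]\times[0,\epsilon^3]$. The geodesic meets such a box with probability of order $\epsilon^2$, and resampling then changes $F$ by an amount of order $\epsilon$. We need these estimates without logarithmic losses. Related estimates appear in [DSV] for the environment around a geodesic, and in [GGH] for the influence of thin strips.

The first lemma is a moving boundary estimate of Novikov's type (cf. [N]).

**Lemma 3.1.** *Let $W$ be a Brownian motion of fixed variance, let $a,T\ge1$, and let $0\le\theta\le C_0T^{-1/2}$. Then*
$$\mathbf P\big(W(u)\le a(1+u)^{1/4}+\theta u\ \text{ for }0\le u\le T\big)\le Ca^2T^{-1/2},$$
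*where $C$ depends on $C_0$.*

*Proof.* Let $\tau$ be the first time $W$ exceeds $f(u)=a(a^4+u)^{1/4}+\theta u$. By optional stopping,
$$\mathbf E[f(u)-W(u);\tau>u]=\mathbf Ef(\tau\wedge u)=a^2+\int_0^uf'(v)\mathbf P(\tau>v)\,dv.$$
The left side is at least $\mathbf E[W(u)^-;\tau>u]$. By Harris' correlation inequality, this is at least $c\sqrt u\,\mathbf P(\tau>u)$. Since $\int_0^Tf'(v)v^{-1/2}dv\le C$, Gronwall's inequality gives the result. ∎

Fix $\sigma>0$ and let $B=[0,\epsilon^2]\times[t,t+\epsilon^3]$, where $[t,t+\epsilon^3]\subset[\sigma,1-\sigma]$ and $\epsilon$ is small. Constants in this section may depend on $\sigma$.

Consider the $(B+z)$-joining, and let $H_z$ be the event that $\gamma$ meets $B+z$. Define
$$\ell(x,s;y,s')=\epsilon^{-1}\mathcal L(z+\epsilon^2x,\,t+\epsilon^3s;\ z+\epsilon^2y,\,t+\epsilon^3s'),\qquad0\le s<s'\le1,$$
and define $\ell'$ in the same way from $\mathcal L^{B+z}$. Let $\Xi$ be the larger of their constants in (L2). Put
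$$F_0=\max_x\,[\mathcal L(p;x,t)+\mathcal L(x,t+\epsilon^3;q)],$$
$$N_z=\max\Big\{\Xi,\ \frac{|\gamma(t)-z|}{\epsilon^2},\ \frac{F-F^{B+z}}{\epsilon},\ \frac{F-F_0}{\epsilon}\Big\}.$$

**Lemma 3.2.** *For every $m\ge0$,*
$$\mathbf E[N_z^m;H_z]\le C_m(1+|z|)^2\epsilon^2,\tag{3.1}$$
$$\int_{\mathbf R}\mathbf E[N_z^m;H_z]\,dz\le C_m\epsilon^2.\tag{3.2}$$

*Proof.* By (2.1), each $L_m$-norm of $N_z$ is at most $C_m\epsilon^{-2}(1+|z|)$, and $\mathbf P(H_z)\le Ce^{-c|z|}$. This gives (3.1) when $|z|>\epsilon^{-1/4}$. Let $|z|\le\epsilon^{-1/4}$. By the same moment bound, we may discard events whose probability is smaller than every power of $\epsilon$.

Set
$$h(x)=\frac{\mathcal L(p;z+\epsilon^2x,t)-\mathcal L(p;z,t)}{\epsilon},\qquad g(y)=\frac{\mathcal L(z+\epsilon^2y,t+\epsilon^3;q)-\mathcal L(z,t+\epsilon^3;q)}{\epsilon},$$
and $\omega(u)=\sup_{[-u,u]}|h|+\sup_{[-u,u]}|g|$. The objects $h$, $g$ and $(\ell,\ell')$ are independent. Let $T=\epsilon^{-2}(1+|z|)^{-2}\ge c\epsilon^{-3/2}$. By (L1) and (L3), the law of $(h,g)$ on $[-T,T]$ is at most $C$ times that of two independent Brownian motions with drifts of size $O(T^{-1/2})$.

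Let $X,Y$ be the rescaled positions of $\gamma$ at the times $t$ and $t+\epsilon^3$. They attain the maximum
$$V=\max_{x,y}\,[h(x)+\ell(x,0;y,1)+g(y)],$$
and $F-F_0\le\epsilon V$. Put $U=\max(|X|,|Y|,2)$. On $H_z$, split the geodesic at a point of the box and apply (2.1) to $\ell$. This gives the upper bound in
$$h(x)+g(x)-C\Xi\log^2(4+|x|)\ \le\ V\ \le\ \omega(U)-\tfrac14U^2+C\Xi\log^2U.\tag{3.3}$$
The lower bound holds for every $x$, by taking $y=x$.

Fix a large power of two $k_0$, and let $K$ be the least power of two $k\ge k_0$ such that
$$U\le k,\qquad\Xi\le\sqrt k,\qquad\omega(k)\le k.$$
On $H_z$, (L2) gives $U\le C\Lambda\log(1/\epsilon)$. Together with the tail of $\Xi$ and the Brownian comparison, this allows us to discard the event $H_z\cap\{K>\epsilon^{-1}\}$.

Suppose that $H_z$ holds and $K=k\le\epsilon^{-1}$. Then $V\le Ck$ and
$$F-F^{B+z}\le\epsilon(\ell-\ell')(X,0;Y,1)\le Ck\epsilon,$$
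so $N_z\le Ck$. By (3.3), for both signs and all $u\ge0$,
$$(h+g)(\pm(k+u))-(h+g)(\pm k)\le Ck(1+u)^{1/4}.\tag{3.4}$$
If $k>k_0$, one of the three conditions fails at $k/2$. It cannot be the first, since $U>k/2$ contradicts (3.3) with $x=0$ when $k_0$ is large. Hence
$$\Xi>\sqrt{k/2}\quad\text{or}\quad\omega(k)>k/2.\tag{3.5}$$

Under the Brownian law, (3.5) and the two events (3.4), restricted to $u\le T/2$, are independent. The probability of (3.5) decays faster than any power of $k$. By Lemma 3.1, each event (3.4) has probability at most $Ck^2T^{-1/2}$. Thus $\mathbf P(H_z,K=k)\le C_mk^{-m-1}/T$ for $k_0\le k\le\epsilon^{-1}$. Summing over $k$ proves (3.1).

For (3.2), first consider $H_z\cap\{N_z\le1+|z|\}$. There $N_z\le C\Lambda$ and $|z-\gamma(t)|\le C\Lambda\epsilon^2$, so this event contributes at most $C\epsilon^2\mathbf E\Lambda^{m+1}$. On the rest of $H_z$, use $N_z^m\le(1+|z|)^{-4}N_z^{m+4}$ and (3.1). ∎

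**Proposition 3.1.** $\ I(B+z)\le C(1+|z|)^2\epsilon^4\ $ *and* $\ \bar I(B)\ge c\epsilon^4$.

*Proof.* The first bound follows from (2.2) and (3.1).

The set of $z$ for which $H_z$ holds has measure at least $\epsilon^2$. Hence (3.2) gives $\mathbf P(F-F_0>n\epsilon)\le C/n$. Fix $n$ for which this bound is at most $1/2$.

Let $\Sigma=\mathbf R\times[t,t+\epsilon^3]$, and let $Z$ be the leftmost maximizer in the definition of $F_0$. In the $\Sigma$-joining,
$$F^\Sigma\ge F_0+\mathcal L^\Sigma(Z,t;Z,t+\epsilon^3).$$
The last term is independent of $\mathcal L$ and has the law of $\epsilon F$. So $F^\Sigma-F\ge n\epsilon$ with probability at least $\frac12\mathbf P(F>2n)>0$. Consequently, for every $z$,
$$c\epsilon^2\le I(\Sigma)\le\sum_{j\in\mathbf Z}I(B+z+j\epsilon^2).$$
Integrate over $z\in[0,\epsilon^2]$. ∎

*Proof of Th. 1.1 (i).* A compact part of $A$ inside $\mathbf R\times(0,1)$ can be covered by $\epsilon_i$-boxes with $\sum\epsilon_i^4$ arbitrarily small. By Prop. 3.1, $I$ vanishes on it. Also, $I$ vanishes on the complement of this strip. Hence $I(A)=0$.

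The symmetries in (L1) are locally bi-Lipschitz for our metric, so they preserve $\mathcal H^4_*$-null sets. The same conclusion therefore holds for every passage time $\mathcal L(p';q')$ in place of $F$. All of these are thus $\mathcal F(A^c)$-measurable. ∎

## 4. Resampling a thinned fractal: The proof of Th. 1.1 (ii)

Fix $0<\delta<1$. For small $r>0$, write
$$\eta=r^{\delta/30},\qquad\lambda=\log(1/r).$$
In this section and the next, constants and the required smallness of $r$ depend only on $\delta$. The main step is the following lemma, which is proved in Section 5.

**Lemma 4.1.** *Let $\epsilon\le\eta^2r$, and let $B$ be an $\epsilon$-box with initial time $t\in[1/2,5/8]$. Let $J$ be a random finite union of $\epsilon$-boxes which do not overlap $B$. Assume that the mean number of these boxes meeting any given $r$-box is at most $9r^{4+\delta}\epsilon^{-4}$, and that either*

*(a) $J\subset\mathbf R\times[t,t+r^3]$ and $\epsilon\ge\eta^2r/4$, or*

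*(b) $J\subset\mathbf R\times[t+r^3,t+8r^3]$.*

*Then $\mathbf E\,\bar I(B,J)\le C\epsilon^4\lambda^{-2}$.*

*Proof of Th. 1.1 (ii).* Choose $\delta$ with $4+\delta<\dim_*A$, and let $r_0$ be a small power of $1/2$. Removability passes to closed subsets and to translates. We may therefore assume that $A$ is a compact subset of $\mathbf R\times[1/2,1/2+r_0^3]$, still of dimension greater than $4+\delta$. Frostman's lemma, applied with the nested grids of $2^{-k}$-boxes, gives a nonzero measure $\nu$ on $A$ which assigns mass at most $\rho^{4+\delta}$ to every $\rho$-box. Grid lines are $\nu$-null.

Let $\epsilon=2^{-k}$ be small. Select each $\epsilon$-box $B$ of the grid independently with probability $\nu(B)\epsilon^{-4}\le1$, and let $J$ be the union of the selected boxes. Order the boxes by time, and within a row by position. Let $J_B$ be the union of the selected boxes which come after $B$. Decomposing according to the last selected box met by $S$, we have
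$$\bar I(J)=\sum_{B\text{ selected}}\big[\bar I(B)-\bar I(B,J_B)\big].\tag{4.1}$$
The set $J_B$ is independent of whether $B$ is selected.

Let $r_*$ be the smallest power of $1/2$ with $\epsilon\le r_*^{1+\delta/15}$. Split $J_B$ into a part of type (a) with $r=r_*$ and parts of type (b) with $r=r_*,2r_*,\dots,r_0$. The bound on $\nu$ gives the hypothesis on the mean number of boxes. By Lemma 4.1 and subadditivity,
$$\mathbf E\,\bar I(B,J_B)\le\frac{C\epsilon^4}{\log(1/r_0)}.$$
Choose $r_0$, depending only on $\delta$, so that this is at most half of the lower bound $c\epsilon^4$ in Prop. 3.1. If $A_\epsilon$ is the union of the grid boxes meeting $A$, then (4.1) yields
$$\bar I(A_\epsilon)\ge\mathbf E\,\bar I(J)\ge\tfrac12c\,\nu(A).$$

As $k\to\infty$, $I(A_\epsilon+z)$ decreases to $I(A+z)$. By (2.1) and (2.2), these functions of $z$ have an integrable majorant. Hence $\bar I(A)>0$. Some translate of $A$ is therefore not removable, and neither is $A$. ∎

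## 5. Stability of the geodesic: The proof of Lemma 4.1

We shall show that, as a rule, the four landscapes in (2.3) have geodesics through a common point between $B$ and $J$. This forces $D=0$. The rarity of distant near-maximizers was used to prove stability of geodesics by Ganguly and Hammond ([GH]).

Call a quantity *negligible* if it is $O(\lambda^{-m})$ for every $m$, uniformly in the other parameters. An event is negligible if its probability is. For example, $\{\Lambda>\lambda^2\}$ is negligible.

**Lemma 5.1.** *Let $s\in[1/4,3/4]$ and $r^2\le\rho\le1$. Outside a negligible event,*
$$\Delta_s(x)\le\eta^{1/2}\rho\quad\text{implies}\quad|x-\gamma(s)|\le\rho^2.$$

*Proof.* Put $\beta=\eta^{1/2}\rho$ and $b=\lambda^{1/4}$. By (2.1), outside a negligible event all points of deficit at most $1$ lie in $[-b,b]$. Condition on $g=\mathcal L(\cdot,s;q)$. By (L3), at the cost of a factor $e^{Cb^3}=r^{-o(1)}$, we may replace the increments of $\mathcal L(p;\cdot,s)$ on $[-b,b]$ by those of a Brownian motion $W$.

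By symmetry, it suffices to bound the probability of the following event $G$: the function $W+g$ comes within $\beta$ of its maximum at distance more than $\rho^2$ to the right of its leftmost maximizer.

Partition $[-b,b]$ into right-closed intervals $Q_j$ of equal length between $\rho^2/4$ and $\rho^2/2$. Let $\xi_j$ be the increment of $W$ across $Q_j$. Condition on the bridge of $W$ over $Q_j$ and on its increments outside $Q_j$. The event $G_j$ that the leftmost maximizer belongs to $Q_{j-1}$ then has the form $\{\xi_j\le\theta_j\}$, possibly with $\theta_j=-\infty$.

An increase of $\xi_j$ raises all values to the right of $Q_j$ by the same amount, relative to those on its left. So $G\cap G_j$ forces $\theta_j-\beta\le\xi_j\le\theta_j$. The standard normal density at $u$ is at most $C(1+|u|)$ times the distribution function at $u$. Therefore
$$\mathbf P(G\cap G_j,\ |\xi_j|\le\lambda\rho)\le C\lambda\beta\rho^{-1}\,\mathbf P(G_j).$$
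The $G_j$ are disjoint, so $\mathbf P(G)\le C\lambda\eta^{1/2}+Cb\rho^{-2}e^{-c\lambda^2}$. This remains negligible after multiplication by $r^{-o(1)}$. ∎

Let $o$ be the point of $\gamma$ at time $t+3r^3/8$.

**Lemma 5.2.** *Outside a negligible event, the following holds. If $\pi$ is a geodesic whose time interval contains $[t+r^3/4,t+r^3/2]$, and its points at these times have deficit at most $\eta r$, then some geodesic with the same endpoints passes through $o$.*

*Proof.* Fix $n$ with $(n/4-1)\delta/30>3$. Divide $[t+r^3/4,t+r^3/2]$ into $2n$ equal parts by times $s_0<\dots<s_{2n}$. By Lemma 5.1 with $\rho=\eta^{1/2}r$, we may assume that every such $\pi$ satisfies $|\pi(s_i)-\gamma(s_i)|\le\eta r^2$ for all $i$. We may also assume $\Lambda\le\lambda^2$.

Divide $\mathbf R$ into cells of length $\eta r^2$. By (L2), the sequence of cells containing $\gamma(s_0),\dots,\gamma(s_n)$ belongs to a nonrandom list of at most $\lambda^Cr^{-2}\eta^{-n-1}$ sequences.

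If $\pi$ avoids $\gamma$ during $[s_0,s_n]$, then each of the $n$ strips contains two disjoint geodesics between the corresponding cells, enlarged threefold. For a given sequence, (L4) and independence bound this probability by $C\eta^{5n/4}$. The total is at most $\lambda^Cr^{-2}\eta^{n/4-1}$, which is negligible.

The same argument applies to $[s_n,s_{2n}]$. Thus $\pi$ meets $\gamma$ in both halves. Replace its part between the two meetings by that of $\gamma$. ∎

We also need a deterministic observation. Fix times $0<s_1<\dots<s_k<1$, and let $\Psi(\mathbf x)$ be the sum of the passage times of $\mathcal L$ along $p,(x_1,s_1),\dots,(x_k,s_k),q$. Write $|\mathbf x|=\max_i|x_i|$.

**Lemma 5.3.** *Suppose that $|\Psi^*(\mathbf x)-\Psi(\mathbf x)|\le\beta(1+|\mathbf x|)$ for all $\mathbf x$, where $\beta\le1$. Then every maximizer $\mathbf x$ of $\Psi^*$ satisfies $|\mathbf x|\le C\Lambda$ and $\Delta_{s_i}(x_i)\le C\beta\Lambda$ for all $i$.*

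*Proof.* Comparing $\mathbf x$ with the positions of $\gamma$, and using (2.1), we have
$$|\mathbf x|^2-C\Lambda^2\le\max_i\Delta_{s_i}(x_i)\le F-\Psi(\mathbf x)\le\beta(2+|\mathbf x|+C\Lambda).$$
Both claims follow. ∎

*Proof of Lemma 4.1.* By translation, we may take $B=[0,\epsilon^2]\times[t,t+\epsilon^3]$. Take $J$ independent of $\mathcal L$, resample $B+z$ and $J+z$, and denote the resulting mixed difference by $D_z$. Probabilities now include the choice of $J$. By (2.3), (3.2) and the Schwarz inequality,
$$\mathbf E\,\bar I(B,J)\le C\epsilon^4\Big(\epsilon^{-2}\int\mathbf P(H_z,\ D_z\ne0)\,dz\Big)^{1/2}.$$
By (3.2), the event $\{N_z>\lambda\}$ makes a negligible contribution to the bracket. It remains to prove that
$$\epsilon^{-2}\int\mathbf P(N_z\le\lambda,\ D_z\ne0)\,dz\quad\text{is negligible.}\tag{5.1}$$

On $\{N_z\le\lambda\}$ we have $|z-\gamma(t)|\le\lambda\epsilon^2$. By Fubini's theorem, an event determined by $(\mathcal L,J)$ and not depending on $z$ thus contributes at most $2\lambda$ times its probability to (5.1). We discard finitely many negligible events of this kind. In particular, we assume $\Lambda\le\lambda^2$, so that only $|z|\le C\lambda^2$ matters. Put $w=r^2\eta^{-2}$.

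*Case (a).* The mean number of boxes of $J$ meeting $[-3w,3w]\times[t,t+r^3]$ is at most
$$C\eta^{-2}r^{4+\delta}\epsilon^{-4}\le C\eta^{20}.$$
So we may assume that there are none. For each $z$, the constants in (L2) of all four landscapes are at most $\lambda^2$, except with probability $Ce^{-c\lambda^2}$. Since $\epsilon\ge\eta^2r/4$, this exception also contributes negligibly to (5.1).

The four landscapes agree outside the strip $\mathbf R\times[t,t+r^3]$. Apply Lemma 5.3 at its two boundary times, with $\beta=r\lambda^C$, and then Lemma 5.1 with $\rho=r/\eta$. At time $t$, all four geodesics are within $w$ of $\gamma(t)$. By (L2), they stay within $3w$ of $z$ throughout the strip, so none meets $J+z$. By Lemma 2.1, resampling $J+z$ changes neither $F$ nor $F^{B+z}$. Hence $D_z=0$.

*Case (b).* Put $t_1=t+r^3/2$, $t_2=t+9r^3$ and $v=\eta^4r^2$. Write
$$M(x,y)=\mathcal K(x,t_1;y,t_2),$$
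and let $M_z$ be the same function after $J+z$ has been resampled. Let $G_z$ be the event that at least one of the following fails:
$$|M_z(z+x,z+y)|\le r\lambda^5(1+|x|+|y|)\quad\text{for all }x,y,\tag{5.2}$$
$$|(M_z-M)(z+x,z+y)|\le\eta r/4\quad\text{for }|x|,|y|\le2w.\tag{5.3}$$

*Step 1: $\mathbf P(G_z)\le C\eta^{10}$.* By stationarity, we may take $z=0$. By (L2), (5.2) fails with probability at most $Ce^{-c\lambda^2}$.

Fix $|x|,|y|\le2w$. Map $(x,t_1)$ and $(y,t_2)$ to $p$ and $q$ by a translation, a scaling and a shear. The slope of the shear is $O(\eta^{-2})$, and $\epsilon/r\le\eta^2$. The image of each box of $J$ is therefore covered by a bounded number of boxes of size comparable to $\epsilon/r$. Their times are bounded away from $0$ and $1$.

On average, at most $C\eta^{-2}r^{4+\delta}\epsilon^{-4}$ boxes of $J$ meet $[-3w,3w]\times\mathbf R$. Their images have spatial coordinates $O(\eta^{-2})$, and we apply Prop. 3.1 to them. The images of the other boxes have spatial coordinates at least $c\eta^{-2}$ in modulus, and we apply (2.2) to their union. By subadditivity,
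$$\mathbf E|(M_0-M)(x,y)|^2\le Cr^2\Big[\eta^{-2}r^{4+\delta}\epsilon^{-4}\cdot\eta^{-4}(\epsilon/r)^4+e^{-c\eta^{-2}}\Big]\le Cr^2\eta^{24}.$$

There are $O(\eta^{-12})$ points of $(v\mathbf Z)^2$ in $[-2w,2w]^2$. By Chebyshev's inequality, $|M_0-M|\le\eta r/8$ at all of them, except with probability $C\eta^{10}$.

After scaling, this square is covered by $O(\eta^{-4})$ unit squares. By (L5), the $1/3$-Hölder constants of both rescaled functions on all these squares are at most $\eta^{-1/6}$, except with probability $C\eta^{10}$. The interpolation error is then at most $Cr\eta^{7/6}\le\eta r/8$. This proves Step 1.

*Step 2: $G_z$ contributes negligibly to (5.1).* Since $G_z$ depends on $z$, we must separate it from the event that $\gamma(t)$ is close to $z$. To do so, we find a short list containing $\gamma(t)$ without looking at the strip $\mathbf R\times(t_1,t_2)$.

Let $Z$ be the smallest first coordinate of a maximizer of
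$$\mathcal L(p;x,t_1)-\frac{(x-y)^2}{t_2-t_1}+\mathcal L(y,t_2;q).$$
For $y\in v\mathbf Z$, let $\gamma_y$ be the a.s. unique geodesic from $p$ to $(y,t_1)$. Put
$$\mathcal T=\{\gamma_y(t):\ y\in v\mathbf Z,\ |y-Z|\le2w\}.$$
This set has at most $C\eta^{-6}$ elements and is independent of $G_z$.

We claim that $\gamma(t)\in\mathcal T$ outside a negligible event. Lemma 5.3 with $\beta=r\lambda^C$, followed by Lemma 5.1 with $\rho=r/\eta$, gives $|Z-\gamma(t_1)|\le w$. Let $y$ be a point of $v\mathbf Z$ nearest to $\gamma(t_1)$. Choose $\alpha<1/2$, depending only on $\delta$, such that $v^\alpha\le\eta^{3/2}r$. By (L5), applied to the two profiles at time $t_1$ on $[-C\lambda^2,C\lambda^2]$, outside a negligible event we have
$$\Delta_{t_1}(y)\le\lambda^Cv^\alpha\le\eta r.$$
All points of $\gamma_y$ then have deficit at most $\eta r$. By Lemma 5.2 and uniqueness, $\gamma_y$ coincides with $\gamma$ up to $o$. This proves the claim.

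The remaining contribution of $G_z$ to (5.1) is at most
$$\epsilon^{-2}\int\mathbf P\big(\operatorname{dist}(z,\mathcal T)\le\lambda\epsilon^2\big)\,\mathbf P(G_z)\,dz\le C\lambda\eta^4,$$
where the distance is the usual one on $\mathbf R$.

*Step 3: on the remaining event, $D_z=0$.* Define $\Psi(x_1,\dots,x_4)$ with the times $t,\ t+\epsilon^3,\ t_1,\ t_2$. Let $\mathcal L^*$ be any of the four landscapes, $\Psi^*$ its corresponding function, and $\mathbf x^*$ a maximizer of $\Psi^*$.

Only two terms of $\Psi^*$ can differ from those of $\Psi$. Since $\Xi\le\lambda$ and $\epsilon\le\eta^2r$, the term for $[t,t+\epsilon^3]$ changes by at most
$$\epsilon\log^2(1/\epsilon)\,\lambda^C(1+|\mathbf x|)\le\eta^2r\lambda^{C'}(1+|\mathbf x|).\tag{5.4}$$
By (5.2) and (L2), the term for $[t_1,t_2]$ changes by at most $r\lambda^C(1+|\mathbf x|)$.

Lemmas 5.3 and 5.1 now show that $|\mathbf x^*|\le C\lambda^2$, and that $x_3^*$ and $x_4^*$ are within $w$ of $\gamma(t_1)$ and $\gamma(t_2)$, respectively. By (L2), the latter points are within $w$ of $z$. So (5.3) applies both at $\mathbf x^*$ and at the positions of $\gamma$. Together with (5.4), it gives $|\Psi^*-\Psi|\le\eta r/2$ at both, whence
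$$\Psi(\mathbf x^*)\ge F-\eta r.$$

Every point of an $\mathcal L$-geodesic from $(x_2^*,t+\epsilon^3)$ to $(x_3^*,t_1)$ thus has deficit at most $\eta r$. By Lemma 5.2, this geodesic can be chosen through $o$. The four landscapes agree between these two times, so for each of them
$$\mathcal L^*(p;q)=\mathcal L^*(p;o)+\mathcal L^*(o;q).$$
The first term is unaffected by resampling $J+z$, and the second by resampling $B+z$. Hence $D_z=0$. This proves (5.1) and the lemma. ∎

## 6. Proof of Cor. 1.1 and Th. 1.2

*Proof of Cor. 1.1.* (i) The fields $\mathcal F(U^\pm)$ are independent and generate $\mathcal F(U^-\cup U^+)$. So the question is whether the graph of $\phi$ is removable.

A bounded part of an $\alpha$-Hölder graph is covered by $C\epsilon^{-3}(1+\epsilon^{3\alpha-2})$ boxes of size $\epsilon$. This is $o(\epsilon^{-4})$ if $\alpha>1/3$, and Th. 1.1 (i) applies.

Let $\phi$ be a fractional Brownian motion of index $\alpha<1/3$. The density of $\phi(t+u)-\phi(t)$ is at most $Cu^{-\alpha}$. Hence, for $a>2$ and $0<u\le1$,
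$$\mathbf E\big[(|\phi(t+u)-\phi(t)|^{1/2}\vee u^{1/3})^{-a}\big]\le Cu^{(2-a)/3-\alpha}.$$
This is integrable at $0$ when $a<5-3\alpha$. By the energy criterion, the graph a.s. has dimension at least $5-3\alpha>4$, and Th. 1.1 (ii) applies.

(ii) Covering by boxes, and taking the product of a Frostman measure with Lebesgue measure, we find for nonempty $\Theta$ that
$$\dim_*(\mathbf R\times\Theta)=2+3\dim\Theta,\qquad\dim_*(\Theta\times\mathbf R)=3+2\dim\Theta.$$
Apply Th. 1.1. ∎

*Proof of Th. 1.2.* For the upper bounds we pass from generators to all functionals as in [WW], Sect. 4. Let $\Phi$ be a Lipschitz function of finitely many passage times $F_i$. The joining gives $I_\Phi\le C\sum_iI_{F_i}$.

Take a compact set which avoids the horizontal lines through the endpoints of the $F_i$. It meets $O(\epsilon^{-5})$ boxes of the $\epsilon$-grid. By Prop. 3.1 and (L1), the $\mu_\Phi$-integral of the number of these boxes met by $S$ is $O(\epsilon^{-1})$. By Fatou's lemma, the part of $S$ in the compact set has finite $\mathcal H^1_*$-measure a.e. The excluded lines are missed by $S$, by (1.1). Thus $\dim_*S\le1$ a.e.

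Such $\Phi$ are dense in $L_2$, and continuity in total variation extends the bound to every $\Phi$. Finally, $\dim\hat S\le\frac13\dim_*S$.

By the last inequality, it suffices to prove sharpness for $\hat S$. Suppose that, for some $0<\beta<1/3$, we had $\dim\hat S<\beta$ a.e. for every $\Phi$. Let $\Theta\subset[0,1]$ be the limit set of dyadic fractal percolation with retention probability $2^{-\beta}$. It meets an interval of length $u$ with probability at most $Cu^\beta$, so it a.s. misses any fixed set of dimension less than $\beta$.

By Fubini's theorem, almost surely $I_\Phi(\mathbf R\times\Theta)=0$ for all $\Phi$ in a countable dense subset of $L_2$. Then $\mathbf R\times\Theta$ is removable. But $\dim\Theta=1-\beta>2/3$ with positive probability (Hawkes [Hw]), which contradicts Cor. 1.1 (ii). ∎
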